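\documentclass[12pt,leqno,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

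\begin{document}
\title{On anomalous dissipation in two-dimensional Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the two-dimensional Navier--Stokes equations can dissipate energy in the inviscid limit, and we find the exact regularity of the initial datum at which this becomes possible. Let the data and the forces converge strongly in $L^2$. Anomalous dissipation occurs for some limit datum with modulus of continuity $m$ if and only if $\int_0^1m(r)^{-3}dr<\infty$. In particular it is excluded for $\cC^{1/3}$ data, with no assumption on the solutions at positive times, and it occurs for every smaller H\"older exponent. It is also excluded for bounded $BV$ data, hence for vortex sheets without a distinguished sign. Finally, anomalous dissipation occurs for a dense set of finite energy data and forces which do not depend on the viscosity. Our examples need a force, but it can be arbitrarily small in $\cC^0_tL^2_x$.
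\end{abstract}

\section{Introduction}

We study the Navier--Stokes equations
\begin{align}\label{eq:ns}
\begin{split}
\partial_tu+\divv(u\otimes u)+\nabla p&=\nu\Delta u+f,\\
\divv u&=0
\end{split}
\end{align}
on $\T^2\times(0,T)$, $\T^2=\R^2/\Z^2$, as the viscosity $\nu>0$ tends to zero. Let $H$ be the space of solenoidal $L^2$ vector fields with zero mean, with norm $\|\cdot\|$ and scalar product $\langle\cdot,\cdot\rangle$. For $u(0)\in H$ and $f\in L^2(0,T;H)$ there is a unique Leray solution, and it satisfies
\begin{equation}\label{eq:energy}
\frac12\|u(t)\|^2+\nu\int_0^t\|\nabla u\|^2\,ds=\frac12\|u(0)\|^2+\int_0^t\langle f,u\rangle\,ds.
\end{equation}
One speaks of anomalous dissipation if the viscous term in \eqref{eq:energy} does not vanish with $\nu$.

In three dimensions this is a basic postulate of turbulence theory. Examples with forcing were given by Bru\`e and De Lellis \cite{BDL}, see also \cite{BCCDS,CP}. In two dimensions no enstrophy is produced, and the theory of Kraichnan and Batchelor \cite{Kr,Ba} takes the absence of anomalous dissipation as its starting point. For data of merely finite energy this reasoning does not apply. The planar Euler equations do have many solutions which lose energy. They exist in $\cC^\alpha$ for all $\alpha<1/3$ by Giri and Radu \cite{GR}. Gebhard and Kolumb\'an \cite{GK} constructed bounded ones with prescribed local dissipation, a notion motivated by the inviscid limit. The question addressed here is whether, and for which data, viscosity can be responsible for a loss of energy in the plane.

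The next subsections state the results and relate them to earlier work. Section \ref{sec:rigid} proves the absence of dissipation above the threshold. Section \ref{sec:flex} constructs dissipating sequences below it. Section \ref{sec:dense} treats data and forces that are independent of the viscosity.

\subsection{Inviscid sequences}

We write $H_w$ for $H$ with its weak topology.

\begin{definition}\label{def:seq}
Let $u_n$ be Leray solutions of \eqref{eq:ns} with viscosities $\nu_n\to0$ and forces $f_n$. We call $(u_n)$ an \emph{inviscid sequence} with datum $v_0$, force $f$ and limit $v$ if
\[
u_n(0)\to v_0\text{ in }H,\quad f_n\to f\text{ in }L^2(0,T;H),\quad u_n\to v\text{ in }\cC^0([0,T];H_w).
\]
It is \emph{dissipative} if $\limsup_n\nu_n\int_0^T\|\nabla u_n\|^2\,dt>0$. The \emph{energy gap} of $v$ is
\begin{equation}\label{eq:gap}
G(t):=\frac12\|v(0)\|^2+\int_0^t\langle f,v\rangle\,ds-\frac12\|v(t)\|^2.
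\end{equation}
\end{definition}

\begin{remark}
a) The third convergence follows from the first two along a subsequence. Fixed data and fixed forces, in particular $f_n=0$, are included.

\noindent b) Without strong convergence of data and forces the question is trivial, as the shear flows $\sin(2\pi nx_2)e_1$ with $\nu_n=n^{-2}$ show.

\noindent c) By \eqref{eq:energy}, for every $t$,
\begin{equation}\label{eq:split}
\frac12\|u_n(t)-v(t)\|^2+\nu_n\int_0^t\|\nabla u_n\|^2\,ds\to G(t).
\end{equation}
Hence $G\geq0$, and $G(t)\to0$ as $t\to0$ by weak continuity of $v$.
\end{remark}

\subsection{The threshold}

A \emph{modulus} is a function $m:(0,1]\to(0,\infty)$ such that, for some $\theta\in(0,\frac12)$, $m(r)r^{-\theta}$ is non-decreasing and $m(r)r^{\theta-1}$ is non-increasing. We write $v_0\in\cC^m$ if $|v_0(x)-v_0(y)|\leq Cm(|x-y|)$.

\begin{theorem}\label{thm:main}
Let $m$ be a modulus.
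\begin{itemize}
\item[(i)] If $\int_0^1m(r)^{-3}\,dr=\infty$, then no inviscid sequence with datum in $\cC^m$ is dissipative.
\item[(ii)] If $\int_0^1m(r)^{-3}\,dr<\infty$, then there is a dissipative inviscid sequence of smooth solutions with datum in $\cC^m$ and with $f_n\to0$ in $\cC^0([0,T];H)$.
\end{itemize}
\end{theorem}

Thus Onsager's exponent $1/3$ is critical for the \emph{initial datum}. Among the moduli that behave like $r^{1/3}|\log r|^a$ near $0$, dissipation is possible exactly for $a>1/3$. Behind this lies an Osgood condition on the energy gap.

\begin{theorem}\label{thm:gap}
\begin{itemize}
\item[(i)] For every inviscid sequence, a subsequence of $\nu_n\|\nabla u_n\|^2$ converges in $L^1(0,T)$ to a non-increasing function $D$ with
\begin{equation}\label{eq:osgood}
D(t)\leq\Big(\int_0^t\frac{ds}{G(s)}\Big)^{-1}.
\end{equation}
In particular, the sequence is not dissipative unless $1/G$ is integrable near $t=0$.
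\item[(ii)] Let $v\in\cC^0([0,T];H_w)$ be a weak solution of the unforced Euler equations with non-increasing energy. Then $v$ is the limit of a dissipative inviscid sequence with force $f=0$ if and only if
\[
\int_0^T\frac{dt}{\|v(0)\|^2-\|v(t)\|^2}<\infty.
\]
\end{itemize}
\end{theorem}

\begin{remark}
a) By (i), anomalous dissipation cannot begin at a positive time, however rough the flow becomes. It also requires energy to be lost at an unbounded rate as $t\to0$.

\noindent b) In both theorems the viscosities $\nu_n\to0$ of the examples can be prescribed.

\noindent c) The examples have two limitations. Their data converge in $L^2$ but are not claimed to be bounded in $\cC^m$. Their forces tend to zero but do not vanish. We do not know whether a dissipative sequence with $f_n\equiv0$ exists.
\end{remark}

\subsection{Comparison to known results}

Uniform Besov bounds on the solutions above the exponent $1/3$ exclude anomalous dissipation in any dimension \cite{CET,DE}. In the plane much less is needed. Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy \cite{CLNS} treated initial vorticities bounded in $L^p$, $p>1$. Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} showed that strong $L^2$ compactness of the solutions suffices. De Rosa and Park \cite{DRP1} covered vorticity measures with nonnegative singular part, see also \cite{ELN,DRM}. In \cite{DRP2} they proved that the dissipation is absolutely continuous in time and with respect to the defect of compactness. Galeati \cite{Gal} showed that it vanishes for Baire generic $L^2$ data.

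The proof of \eqref{eq:osgood} uses the enstrophy balance in the manner of \cite{CLNS,LMP,DRP2}. The new point is to integrate it against the energy gap down to $t=0$. This gives results for data whose vorticity is not a measure and whose regularity is not known to propagate. In the opposite direction we are not aware of any earlier dissipative sequence in the sense of Definition \ref{def:seq}.

In our examples the energy is dissipated in a closed jet of width $\sqrt\nu$. The force is too weak to create the enstrophy of this jet, so the jet has to be present from the start. Initially it is very long and has little energy. As it is shortened, it draws energy from its surroundings by the mechanism of Orr \cite{Orr}. The energy is brought to it by a Reynolds stress, which we produce at the cost of a force that is small in $L^2$.

That $L^2$-small forces can steer a planar ideal fluid goes back to Shnirelman \cite{Sh}. We use concentrated Mikado flows \cite{DS,MS,CL}, a temporal corrector as in \cite{BV}, and the classical correction of a vortex core in a strain field \cite{Gallay}. Fast vortex dipoles were used as building blocks by Bru\`e, Colombo and Kumar \cite{BCK}. Here they are steered by exchanging vorticity with the surrounding fluid.

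\subsection{Vortex sheets}

\begin{corollary}\label{cor:sheet}
No inviscid sequence with datum in $BV\cap L^\infty$ or in $W^{1/3,3}$ is dissipative.
\end{corollary}

This covers all piecewise smooth vortex sheets, whatever the sign of their strength, and it needs no bound on the vorticity of the approximating data. In particular, the energy lost by the Kelvin--Helmholtz solutions of \cite{Sz,GK} is never removed by viscosity. If such a solution is the limit of an inviscid sequence with force $f=0$, then by \eqref{eq:split} all the missing energy is still present in $u_n-v$.

\subsection{A density result}

The data and the force need not depend on the viscosity.

\begin{theorem}\label{thm:dense}
Let $\bar v_0\in H$, $\bar f\in\cC^0([0,T];H)$ and $\eta,\eta'>0$. There are $v_0\in H$ and $f\in\cC^0([0,T];H)$ with
\[
\|v_0-\bar v_0\|<\eta,\qquad\sup_t\|f(t)-\bar f(t)\|<\eta',
\]
such that the Leray solutions $u^\nu$ with datum $v_0$ and force $f$ satisfy
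\[
\limsup_{\nu\to0}\ \nu\int_0^T\|\nabla u^\nu\|^2\,dt\geq\frac{\eta^2}{50}.
\]
\end{theorem}

The lower bound does not depend on $\eta'$. For $\bar v_0=0$ and $\bar f=0$, a fixed fraction of the initial energy is dissipated while the work of the force is as small as we please.

\section{Absence of dissipation}\label{sec:rigid}

\subsection{The enstrophy balance}

\begin{proof}[Proof of Theorem \ref{thm:gap} (i)]
Put $D_n=\nu_n\|\nabla u_n\|^2$ and $g_n=-\nu_n\Delta u_n$. For positive times Leray solutions are strong, and the enstrophy balance reads
\begin{equation}\label{eq:enstrophy}
\dot D_n=-2\|g_n\|^2+2\langle g_n,f_n\rangle\leq-\|g_n\|^2+\|f_n\|^2.
\end{equation}
Fix $s>0$. By \eqref{eq:energy}, $D_n\leq C/s$ at some time in $(0,s)$. So $g_n$ is bounded in $L^2(s,T;H)$ and $D_n$ is bounded in $BV([s,T])$. For every $F\in L^2(0,T;H)$ we have
\begin{equation}\label{eq:weaknull}
\int_s^T|\langle g_n,F\rangle|\,dt\to0.
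\end{equation}
Indeed, this is clear for smooth $F$, and the general case follows by density. Since $f_n\to f$ strongly, also $\langle g_n,f_n\rangle\to0$ in $L^1(s,T)$.

By Helly's theorem a subsequence of $D_n$ converges at every point of $(0,T]$ to a function $D$, which is non-increasing by \eqref{eq:enstrophy}. By \eqref{eq:split}, $\limsup_n\int_0^sD_n\leq G(s)\to0$ as $s\to0$. Hence $D_n\to D$ in $L^1(0,T)$.

Let $D(t)>0$ and $0<s<t$. For large $n$, \eqref{eq:enstrophy} gives $D_n\geq D(t)/2$ on $[s,t]$, and then
\[
\frac1{D_n(t)}\geq\int_s^t\frac{2\|g_n\|^2}{D_n^2}\,d\tau-o(1).
\]
Now $D_n=\langle g_n,u_n\rangle\leq\|g_n\|\,\|u_n-v\|+|\langle g_n,v\rangle|$. By \eqref{eq:weaknull} the last term tends to zero a.e. along a subsequence, and $\limsup_n\|u_n-v\|^2\leq2G$ by \eqref{eq:split}. So the lower limit of the integrand is at least $1/G$ a.e. Fatou's lemma and $s\to0$ give \eqref{eq:osgood}. The last assertion follows by applying this to arbitrary subsequences.
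\end{proof}

\subsection{The initial loss of energy}

\begin{lemma}\label{lem:compare}
Let $w$ be a smooth unforced Euler solution with zero mean and $\int_0^t\|\nabla w\|_\infty\,ds\leq1$. Then every inviscid sequence satisfies
\[
G(t)\leq C\big(\|v_0-w(0)\|^2+t\|f\|^2_{L^2(0,T;H)}\big).
\]
\end{lemma}
\begin{proof}
The usual relative energy computation gives
\[
\frac{d}{dt}\frac12\|u_n-w\|^2+D_n\leq\|\nabla w\|_\infty\|u_n-w\|^2+\|f_n\|\|u_n-w\|+\nu_n\|\Delta w\|\|u_n\|.
\]
By Gr\"onwall's inequality, $\frac12\|u_n(t)-w(t)\|^2+\int_0^tD_n$ obeys the stated bound up to $o(1)$. By \eqref{eq:split} it converges to $G(t)+\frac12\|v(t)-w(t)\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Let $w$ be the Euler solution whose datum is the mollification of $v_0$ at scale $r$. Then
\[
\|v_0-w(0)\|\leq Cm(r),\qquad\|w(0)\|_{\cC^{1\pm\theta}}\leq Cm(r)r^{-1\mp\theta}.
\]
For $s=1\pm\theta$ the pressure satisfies $\|\nabla p\|_{\cC^s}\leq C\|\nabla w\|_\infty\|w\|_{\cC^s}$, and hence
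\[
\|w(t)\|_{\cC^s}\leq C\|w(0)\|_{\cC^s}\exp\Big(C\int_0^t\|\nabla w\|_\infty\Big),
\]
see \cite[Section 7.1]{BCD}. Moreover $\|\nabla w\|_\infty^2\leq C\|w\|_{\cC^{1-\theta}}\|w\|_{\cC^{1+\theta}}$. By continuity, $\int_0^t\|\nabla w\|_\infty\leq1$ for $t\leq cr/m(r)$.

Put $m_j=m(2^{-j})$ and $t_j=c2^{-j}/m_j$, so that $t_{j+1}\leq2^{-\theta}t_j$. Lemma \ref{lem:compare} gives $G\leq C(m_j^2+t_j)$ on $[0,t_j]$. Therefore, for every large $J$,
\[
\int_0^{t_J}\frac{dt}{G}\geq c\sum_{j\geq J}\min\big\{1,2^{-j}m_j^{-3}\big\}=\infty,
\]
and Theorem \ref{thm:gap} (i) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sheet}]
We claim that for all large $\Lambda$ there is a $C\Lambda$-Lipschitz field $\tilde w$ with $\|v_0-\tilde w\|^2\leq C/\Lambda$. For $v_0\in BV\cap L^\infty$ take the Lipschitz truncation at height $\Lambda$ of the maximal function of $|Dv_0|$. It is bounded and agrees with $v_0$ outside a set of measure $C/\Lambda$.

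For $v_0\in W^{1/3,3}$ the function $g(x)=(\int|v_0(x)-v_0(y)|^3|x-y|^{-3}dy)^{1/3}$ is in $L^3$. Comparing with averages over a ball, we get for $x,y$ outside a null set
\[
|v_0(x)-v_0(y)|\leq C|x-y|^{1/3}(g(x)+g(y))\leq\Lambda|x-y|+h(x)+h(y),
\]
where $h=Cg^{3/2}\Lambda^{-1/2}$. Define $\tilde w(x)=\inf_y(v_0(y)+h(y)+\Lambda|x-y|)$ componentwise. Each component differs from that of $v_0$ by at most $h$, which proves the claim.

Let $w(0)$ be the projection of $\tilde w$ to $H$, mollified at scale $\Lambda^{-2}$. Then $\|v_0-w(0)\|^2\leq C/\Lambda$. The vorticity $\omega$ of the Euler solution $w$ satisfies $\|\omega\|_\infty\leq C\Lambda$, and $\|\nabla\omega\|_\infty\leq C\Lambda^3$ as long as $\int_0^t\|\nabla w\|_\infty\leq1$. The logarithmic estimate for the Biot--Savart law then gives $\|\nabla w\|_\infty\leq C\Lambda\log\Lambda$. So Lemma \ref{lem:compare} applies with $t=c/(\Lambda\log\Lambda)$. It yields $G(t)\leq Ct|\log t|$ for small $t$, and $1/G$ is not integrable.
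\end{proof}

\section{Construction of dissipative sequences}\label{sec:flex}

Let $\PP$ be the orthogonal projection of $L^2$ onto $H$, let $x^\perp=(-x_2,x_1)$, and put
\[
\cN(v):=\partial_tv+\PP\divv(v\otimes v)=\partial_tv+\PP\big((\curl v)v^\perp\big).
\]
All velocities and forces take values in $H$, and all stresses are symmetric. In this section every limit is uniform in $t\in[0,T]$.

\begin{definition}\label{def:sub}
A \emph{dissipative subsolution} $(v,R,f,\sigma,e,D)$ consists of smooth fields $v,f$, a smooth positive definite stress $R$, a number $\sigma>0$ and smooth positive functions $e,D$ on $[0,T]$, such that
\begin{gather}
\cN(v)+\PP\divv R=f,\qquad\frac{d}{dt}\frac1D=\frac1e,\label{eq:sub1}\\
\frac12\int_{\T^2}\tr R\,dx+2e(t)+\int_0^tD\,ds<\sigma+G(t)\quad\text{on }[0,T].\label{eq:sub2}
\end{gather}
\end{definition}

Here $G$ is given by \eqref{eq:gap}, so that $G(t)=-\int_0^t\int R:\nabla v$. The number $\sigma$ is the energy added to the datum, and $e$ will be the energy of the jet.

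\begin{proposition}\label{prop:realize}
For every dissipative subsolution there are smooth solutions $u^\nu$ of \eqref{eq:ns} with smooth forces $f^\nu$ such that, as $\nu\to0$,
\[
u^\nu\rightharpoonup v,\quad\|f^\nu-f\|\to0,\quad\nu\|\nabla u^\nu\|^2\to D,\quad\tfrac12\|u^\nu(0)-v(0)\|^2\to\sigma.
\]
\end{proposition}

Section \ref{sec:jet} constructs the jet. Sections \ref{sec:mikado} and \ref{sec:dipoles} replace the stress by a velocity field that stays away from the jet. Section \ref{sec:conclusion} combines the two.

\subsection{Viscous jets}\label{sec:jet}

Let $\Sigma\subset\T^2$ be a smooth closed curve bounding a topological disc. Near $\Sigma$ let $n$ be the signed distance, positive outside, and let $\bn=\nabla n$, $\bt=\nabla^\perp n$. Let $\kappa\in\cC^\infty(\T^2)$ agree with $\Delta n$ near $\Sigma$, and define
\[
\cF(\Sigma):=\PP(\mathbf 1_{\rm ext}\nabla\kappa)\in H,
\]
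where $\mathbf 1_{\rm ext}$ is the indicator function of the exterior. This depends only on $\kappa|_\Sigma$, and it is continuous under $\cC^4$ perturbations of $\Sigma$.

If $\varrho$ is supported near $0$ and has primitive $\hat\varrho$, then $\divv(\varrho(n)\bt\otimes\bt)=-\kappa\nabla(\hat\varrho(n))$. This equals $\hat\varrho(n)\nabla\kappa$ up to a gradient. Hence, for nonnegative $\varrho$ converging to the Dirac mass at $0$,
\begin{equation}\label{eq:curvature}
\PP\divv(\varrho(n)\,\bt\otimes\bt)\to\cF(\Sigma)\quad\text{strongly in }H.
\end{equation}

\begin{lemma}\label{lem:jet}
Let $u$ be smooth, and let $\Sigma_t$ be a curve as above which is transported by $u$ and has length $L(t)$. Let $\Psi(y,t)$ solve $\partial_t\Psi=L^2\partial_y^2\Psi$ on $\R$ with Schwartz datum, and put
\[
e_\Psi=\frac{1}{2L^2}\int_\R(\partial_y\Psi)^2dy,\qquad D_\Psi=\int_\R(\partial_y^2\Psi)^2dy.
\]
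There are smooth $u^\nu\rightharpoonup u$ such that $\frac12\|u^\nu-u\|^2\to e_\Psi$, $\nu\|\nabla u^\nu\|^2\to D_\Psi$ and
\[
\cN(u^\nu)-\nu\Delta u^\nu\to\cN(u)+\frac{2e_\Psi}{L}\cF(\Sigma_t)\quad\text{in }H.
\]
\end{lemma}
\begin{proof}
We first reduce to the case that the curve is stretched uniformly, that is
\begin{equation}\label{eq:uniform}
\bt\otimes\bt:\nabla u=\dot L/L\quad\text{on }\Sigma_t.
\end{equation}
Both sides have the same integral over $\Sigma_t$. So there is a smooth $\beta(x,t)$ with $\bt\cdot\nabla\beta=\dot L/L-\bt\otimes\bt:\nabla u$ on $\Sigma_t$. Take $\chi\in\cC_c^\infty(-1,1)$ with $\chi(y)=y$ near $0$, and for small $a>0$ put $b=\nabla^\perp(a\beta\chi(n/a))$. On $\Sigma_t$ we have $b=\beta\bt$. So $u+b$ transports $\Sigma_t$ and satisfies \eqref{eq:uniform}.

The field $b$ is supported in $\{|n|<a\}$, and it is a function of $(x,t,n/a)$ with $\cC^1$ norm bounded independently of $a$. On its support $(\partial_t+(u+b)\cdot\nabla)n=O(a)$. Hence $(\partial_t+(u+b)\cdot\nabla)b+b\cdot\nabla u$ is bounded, and both $\|b\|$ and $\|\cN(u+b)-\cN(u)\|$ are $O(\sqrt a)$. By a diagonal argument we may therefore assume \eqref{eq:uniform}.

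Write $\mathrm D_t=\partial_t+u\cdot\nabla$. On $\Sigma_t$ the function $\mathrm D_tn$ vanishes and has normal derivative $\bn\otimes\bn:\nabla u=-\dot L/L$. Thus $\mathrm D_t(Ln)=O(n^2)$. Set
\[
\psi=\nu^{1/4}L^{-2}\Psi(Ln/\sqrt\nu,t),\qquad W=\nabla^\perp\psi,\qquad u^\nu=u+W.
\]
Here $\psi$ is tacitly multiplied by a fixed cutoff in $n$, which causes errors smaller than any power of $\nu$. Then $W=U\bt$ with $U=\nu^{-1/4}L^{-1}\partial_y\Psi$. Integration in normal coordinates gives $W\rightharpoonup0$, the limits of the energy and the dissipation, and $\int U^2dn\to2e_\Psi/L$. By \eqref{eq:curvature}, $\PP\divv(W\otimes W)\to2e_\Psi L^{-1}\cF(\Sigma_t)$.

It remains to treat the linear terms. Up to uniform errors $O(\nu^{1/4})$,
\[
\mathrm D_tU=-\frac{\dot L}{L}U+\nu^{-1/4}L\,\partial_y^3\Psi,\quad\bt\cdot(W\cdot\nabla u)=\frac{\dot L}{L}U,\quad\nu\Delta W=\nu^{-1/4}L\,\partial_y^3\Psi\,\bt.
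\]
Since $\mathrm D_t\bt$ is normal, the tangential components cancel. Therefore
\[
\mathrm D_tW+W\cdot\nabla u-\nu\Delta W=gU\bn+O(\nu^{1/4})
\]
with a smooth function $g$ independent of $\nu$. Finally $\PP(gU\bn)=\PP(g\nabla\psi)=-\PP(\psi\nabla g)\to0$.
\end{proof}

\subsection{Reducing the stress}\label{sec:mikado}

Let $\Omega_t$ be the image of a connected open subset of $\T^2$ under a smooth isotopy, and let $\Omega=\{(x,t):x\in\Omega_t,\ t\in[0,T]\}$.

\begin{proposition}\label{prop:stress}
Let $v$ be smooth and $R=\chi^2R_+$, where $R_+$ is smooth and positive definite and $\chi\in\cC_c^\infty(\Omega)$. Assume that
\begin{equation}\label{eq:balance}
\frac{d}{dt}\frac12\int\tr R\,dx=-\int R:\nabla v\,dx.
\end{equation}
Then there are smooth $u_\lambda\rightharpoonup v$ such that, as $\lambda\to\infty$,
\[
\|u_\lambda-v\|^2\to\int\tr R\,dx,\qquad\cN(u_\lambda)\to F:=\cN(v)+\PP\divv R\quad\text{in }H.
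\]
Moreover, $u_\lambda-v\to0$ uniformly outside $\Omega$, together with five space derivatives.
\end{proposition}

From now on $\lambda$ is a large integer, and constants may depend on $v$, $R$, $\Omega$ and $T$. The first step makes the stress small, though not its divergence.

\begin{lemma}\label{lem:mikado}
There are smooth $v_1,R_1$ with $\cC^4$ norms at most $\lambda^C$, such that $v_1-v$ and $R_1$ are supported in $\supp\chi$, and the following quantities are $O(\lambda^{-1/2})$:
\begin{gather*}
\|v_1-v\|_{L^1},\qquad\|v_1-v\|^2-\int\tr R\,dx,\qquad\|\cN(v_1)+\PP\divv R_1-F\|,\\
\|R_1\|_{L^1},\qquad\int_0^t\!\!\int R_1:\nabla v_1\,dx\,ds.
\end{gather*}
\end{lemma}
\begin{proof}
Locally $R_+$ is a positive combination of three rank-one matrices with rational directions. By a partition of unity, $R=\sum_ja_j^2\xi_j\otimes\xi_j$. Here the sum is finite, the $a_j$ are smooth multiples of $\chi$, and $\xi_j=k_j^\perp/|k_j|$ with pairwise non-parallel $k_j\in\Z^2$.

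Fix $W_0\in\cC_c^\infty(0,1)$ with $\int W_0=0$ and $\int W_0^2=1$. Let $W$ be $1$-periodic with $W(s)=\lambda^{1/2}W_0(\lambda s)$ on $[0,1]$, and let $\hat W(s)=\int_0^sW$. With $W_j=W(\lambda k_j\cdot x)$ put
\[
w=\sum_j\nabla^\perp\Big(\frac{a_j\hat W(\lambda k_j\cdot x)}{\lambda|k_j|}\Big)=\sum_ja_jW_j\xi_j+O(\lambda^{-1}),\qquad v_1=v+w.
\]
We have $\|W_j\|_{L^1}\leq C\lambda^{-1/2}$, and $\|W_iW_j\|_{L^1}\leq C\lambda^{-1}$ for $i\neq j$. So
\[
S=v\otimes w+w\otimes v+w\otimes w-\sum_ja_j^2W_j^2\xi_j\otimes\xi_j
\]
is $O(\lambda^{-1/2})$ in $L^1$. Up to $O(\lambda^{-1})$ in $H$,
\[
\cN(v_1)-F=\PP\divv S+\PP\sum_j\big(\partial_ta_j\,W_j+(\xi_j\cdot\nabla a_j^2)(W_j^2-1)\big)\xi_j.
\]
The primitives of $W$ and $W^2-1$ are periodic and bounded independently of $\lambda$. For such a primitive $P$ and smooth $b$,
\[
bP'(\lambda k_j\cdot x)\xi_j=\divv\Big(\frac{bP(\lambda k_j\cdot x)}{\lambda|k_j|^2}(\xi_j\otimes k_j+k_j\otimes\xi_j)\Big)+O(\lambda^{-1}).
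\]
Let $-R_1$ be the sum of $S$ and these matrices. This gives all the claims except the last. For that, test the equation for $v_1$ with $v_1$:
\[
\int_0^t\!\!\int R_1:\nabla v_1=\Big[\frac12\int(|v|^2+\tr R)\,dx\Big]_0^t-\int_0^t\langle F,v\rangle+O(\lambda^{-1/2}).
\]
The main terms cancel by \eqref{eq:balance}.
\end{proof}

\subsection{Steered dipoles}\label{sec:dipoles}

A vortex dipole with circulations $\pm\Gamma$ that travels in the direction $\be$ carries the stress $\frac{\Gamma^2}{2\pi}\be\otimes\be$. Its path bends if the two circulations differ slightly. We steer $M$ dipoles by moving vorticity between their cores and the nearby fluid. For each dipole this takes a force of order $\Gamma^2\sim1/M$. These forces are almost orthogonal, so their sum is small in $L^2$.

\begin{proof}[Proof of Proposition \ref{prop:stress}]
Let $v_1,R_1$ be as in Lemma \ref{lem:mikado} and put $\delta=\lambda^{-1/3}$. We use parameters
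\[
\lambda^{-1}\gg r\gg\rho\gg\mu^{-1}\gg M^{-1}\gg h\gg\eps,
\]
each a fixed and sufficiently high power of the preceding one. Exponents denoted by $C$ do not depend on these choices. Note that $|\log\eps|=O(\log\lambda)$. Define $\Gamma>0$ by $M\Gamma^2=2\pi\delta$.

Let $K$ be the Biot--Savart kernel of $\T^2$. Near $0$ it differs from $K_0(x)=x^\perp/(2\pi|x|^2)$ by a smooth odd field. Fix a radial $\varphi\in\cC_c^\infty(B_1)$, $\varphi\geq0$, which has integral $1$ and is a positive constant near $0$. Let $\varphi_a=a^{-2}\varphi(\cdot/a)$ and $K_a=K*\varphi_a$ for $a>0$.

\textbf{Step 1.} We choose the tracks of the dipoles. Let $\phi_0(x)=(x_1^2+4x_2^2)^{1/2}$, and let $\Pi$ be the arclength average of $\bt\otimes\bt$ over the ellipse $\{\phi_0=1\}$. It is not a multiple of $\id$. Let $O_j$ be the rotation by $j\pi/4$, $j=1,\dots,4$. The traceless parts of the matrices $O_j\Pi O_j^T$ are $\pm B_1,\pm B_2$, where $B_1,B_2$ is a basis of the traceless symmetric matrices.

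Write the traceless part of $R_1$ as $2\alpha_1B_1+2\alpha_2B_2$. Fix a nonzero $\chi_1\in\cC_c^\infty(\Omega;[0,1])$ which equals $1$ on $\supp\chi$ and does not vanish on any time slice. To $\pm B_l$ assign the weight
\[
\chi_1\big((\lambda^{-2}+\alpha_1^2+\alpha_2^2)^{1/2}+s(t)\big)\pm\alpha_l.
\]
Since $\|R_1\|_{L^1}\ll\delta$, we can choose $s(t)>0$ so that these four weights $m_j\geq0$ satisfy
\[
\sum_j\int m_j\,dx=\delta,\qquad\sum_jm_jO_j\Pi O_j^T-R_1\in\R\id,\qquad\|m_j\|_{\cC^2}\leq\lambda^C.
\]

Next we choose a smooth path $(y(t),O(t))\in\Omega_t\times SO(2)$. Divide $[0,T]$ into intervals $I$ and $\T^2$ into squares $Q$, all of size about $\mu^{-2}$. During $I$, for each $Q$ and $j$, the path rests for the time $(1-\mu^{-2})\delta^{-1}\int_I\int_Qm_j$ at $(y,O_j)$, where $y\in Q$ is a point at which $m_j$ is positive at some time in $I$. The remaining time is used for the transitions. As $\Omega_t$ is connected, this can be done with $\|(y,O)\|_{\cC^2}\leq\mu^C$, and with $y(t)$ at a distance from $\partial\Omega_t$ that is bounded below independently of $\lambda$.

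Put $\phi(x,t)=\phi_0(O(t)^T(x-y(t)))$ and $r_i=r(1+i/M)$ for $i=1,\dots,M$. The $i$-th track is the ellipse $\{\phi=r_i\}$. Let $S_i(x,t)$ be the sum over $j$ of the arclength averages of $m_j(x-\xi,t)\,\bt\otimes\bt(\xi)$ over $\xi\in O_j\{\phi_0=r_i\}$. Up to a multiple of $\id$,
\begin{equation}\label{eq:Si}
S_i=R_1+O(\lambda^Cr)\quad\text{in }\cC^1.
\end{equation}
Put $S=M^{-1}\sum_iS_i$.

\textbf{Step 2.} We define the motion. The unknowns are $2M$ points $x_i^\pm(t)$ and a solenoidal field $z(t)\in\cC^5(\T^2)$. Write
\[
q_i=x_i^+-x_i^-=d_i\be_i^\perp,\qquad\be_i=(\cos\theta_i,\sin\theta_i),\qquad c_i=\frac{\Gamma}{2\pi d_i}.
\]
Let $\Theta_i(x,t)$ be the angle of the vector $\nabla^\perp\phi-(\phi-r_i)\nabla\phi$. The circulations are $\Gamma_i^-=-\Gamma$ and $\Gamma_i^+=\Gamma+\gamma_i$, where
\begin{equation}\label{eq:feedback}
\gamma_i=\Gamma d_i\kappa_i,\qquad\kappa_i=\be_i\cdot\nabla\Theta_i(x_i^+,t)-\sin\big(\theta_i-\Theta_i(x_i^+,t)\big).
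\end{equation}
Using $\alpha,\beta$ for the indices $(i,\pm)$, we solve
\begin{align}
\dot x_\alpha&=(v_1+z)(x_\alpha)+\sum_{\beta\neq\alpha}\Gamma_\beta K(x_\alpha-x_\beta),\label{eq:ode}\\
\partial_tz&=\PP\divv(S*\varphi_\rho)-\sum_i\dot\gamma_iK_\rho(\cdot-x_i^+).\label{eq:z}
\end{align}
Here $\dot\gamma_i$ is expressed through \eqref{eq:feedback} and \eqref{eq:ode}, so this is an ordinary differential equation in a Banach space. Its solutions are smooth in $x$ and $t$. Initially we take $z=0$, $d_i=h$, $\phi(x_i^+)=r_i$ and $\theta_i=\Theta_i(x_i^+)$.

Consider the maximal time interval on which
\begin{equation}\label{eq:boot}
\frac h2\leq d_i\leq2h,\quad|\phi(x_i^+)-r_i|\leq\frac{r}{4M},\quad|\theta_i-\Theta_i(x_i^+)|\leq1,\quad\|z\|_{\cC^5}\leq1.
\end{equation}
There $|x_i^+-x_l^+|\geq cr|i-l|/M$ and $|\gamma_i|\leq Ch/r$. So near each dipole the field of the other dipoles is $O(M^Ch)$ in $\cC^2$. From \eqref{eq:ode} we obtain
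\begin{align}\label{eq:dipole}
\begin{split}
\dot x_i^+&=c_i\be_i+O(M^C),\qquad\dot\theta_i=c_i\kappa_i+O(M^C),\\
\dot d_i/d_i&=-\be_i\otimes\be_i:\nabla(v_1+z)(x_i^+)+O(M^Ch).
\end{split}
\end{align}
Since $|\nabla^k\Theta_i|\leq Cr^{-k}$ near the tracks and $\Gamma d_ic_i=\delta/M$, it follows that
\begin{equation}\label{eq:gammadot}
|\dot\gamma_i|\leq\frac{C}{Mr^2}.
\end{equation}

\textbf{Step 3.} We improve each bound in \eqref{eq:boot}, so that the solution exists on $[0,T]$. Let $X=\theta_i-\Theta_i(x_i^+)$ and $Y=\phi(x_i^+)-r_i$. By \eqref{eq:feedback} and \eqref{eq:dipole},
\[
\frac{\dot X}{c_i}=-\sin X+O(M^Ch),\qquad\frac{\dot Y}{c_i}=-\frac{|\nabla\phi|\,Y}{\sqrt{1+Y^2}}+O(|X|+M^Ch).
\]
As $|\nabla\phi|\geq1$, both $X$ and $Y$ remain $O(M^Ch)$.

Thus the dipole follows its track. A revolution takes time $O(M^Ch)$, during which $y$, $O$ and $\log c_i$ change by $O(M^Ch)$. We average first over each revolution and then over each interval $I$. For every smooth matrix field $\Phi(x,t)$ this gives
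\begin{equation}\label{eq:average}
\delta\int_0^t\be_i\otimes\be_i:\Phi(x_i^+,s)\,ds=\int_0^t\!\!\int S_i:\Phi\,dx\,ds+O\big(\mu^{-1}\|\Phi\|_{\cC^1}\big).
\end{equation}

By \eqref{eq:dipole} we have $\Gamma\dot q_i=-\gamma_ic_i\be_i+O(M^Ch)$. Hence for smooth $g(x)$, evaluated at $x_i^+$,
\[
\dot\gamma_i\,g=\frac{d}{dt}\big(\gamma_ig+\Gamma q_i\cdot\nabla g\big)-\frac\delta M\nabla^2g(\be_i,\be_i^\perp)+O\big(M^Ch\|g\|_{\cC^2}\big).
\]
The bracket is $O(M^Ch\|g\|_{\cC^1})$. We apply this to $g=K_\rho(x-\cdot)$ and its derivatives in $x$. Taking the curl shows that $-\nabla^2K_\rho(\be,\be^\perp)=\PP\divv(\be\otimes\be\,\varphi_\rho)$ for every unit vector $\be$. So by \eqref{eq:average} the time integrals of the two terms in \eqref{eq:z} cancel, up to
\begin{equation}\label{eq:zsmall}
\|z\|_{\cC^5}\leq\rho^{-C}\mu^{-1}+M^Ch\leq r.
\end{equation}
Finally, \eqref{eq:dipole}, \eqref{eq:average} with $\Phi=\nabla v_1$, \eqref{eq:Si} and Lemma \ref{lem:mikado} give
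\[
\log\frac{d_i}{h}=-\frac1\delta\int_0^t\!\!\int R_1:\nabla v_1+O(\lambda^Cr)=O(\lambda^{-1/6}).
\]

\textbf{Step 4.} We replace the point vortices by smooth cores. Let $\psi_0$ be radial with $\Delta\psi_0=\varphi$. Then $p=\psi_0'$ is positive on $(0,\infty)$, and $V=\varphi'/p\in\cC_c^\infty(0,1)$. Let $k(s)$ solve $k''+k'/s-4k/s^2=Vk$ with $k=s^2$ near $0$. Since $p''+p'/s-p/s^2=Vp$, we have $(sp^2(k/p)')'=3kp/s$. So $k/p$ is positive and increasing. For $s\geq1$ we have $p=1/(2\pi s)$, and therefore $k=k_1s^2+k_2s^{-2}$ with $k_1>0$.

For a harmonic quadratic form $Q$ put
\[
\Psi_Q(y)=\frac{k(|y|)}{k_1|y|^2}Q(y),\qquad\zeta_Q=\Delta\Psi_Q=V\Psi_Q.
\]
Then $\zeta_Q$ is supported in $B_1$, has zero mean, and satisfies
\begin{equation}\label{eq:core}
\nabla^\perp\Psi_Q=\nabla^\perp Q+K_0*\zeta_Q,\qquad\varphi\nabla\Psi_Q+\zeta_Q\nabla\psi_0=\nabla(\varphi\Psi_Q).
\end{equation}

Consider the field $v_1+z+\sum_\beta\Gamma_\beta K(\cdot-x_\beta)-\Gamma_\alpha K_0(\cdot-x_\alpha)$ near $x_\alpha$. By \eqref{eq:ode}, its expansion in $y=x-x_\alpha$ is
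\[
\dot x_\alpha+\nabla^\perp\big(Q_\alpha(y)+b_\alpha|y|^2\big)+O(h^{-C}|y|^2),
\]
where $Q_\alpha$ is harmonic. The coefficients of $Q_\alpha$, the numbers $b_\alpha$, and their time derivatives are $O(h^{-C})$. Define
\[
\omega_\alpha=\Gamma_\alpha\varphi_\eps(y)+\zeta_{Q_\alpha}(y/\eps),\qquad U=\nabla^\perp\psi=\sum_\alpha K*\omega_\alpha,\qquad u_\lambda=v_1+z+U,
\]
where $\psi$ has zero mean.

Each dipole has size $O(h)$ and total circulation $O(h/r)$. So $\|\psi\|_{L^2}\leq M^Ch^{1/2}$, and $U=O(M^Ch)$ in $\cC^5$ outside $\Omega$. Different dipoles have interaction energy $O(M^Ch)$. Hence
\[
\|U\|^2\leq CM\Gamma^2|\log\eps|+M^Ch\to0.
\]
With \eqref{eq:zsmall} and Lemma \ref{lem:mikado} this proves all the claims except the one on $\cN(u_\lambda)$.

\textbf{Step 5.} For a constant vector $a$ we have $K*(a\cdot\nabla\omega)=\PP(\omega a^\perp)$. Also, a constant vorticity contributes only a gradient to $(\curl u_\lambda)u_\lambda^\perp$. Therefore
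\begin{align*}
\cN(u_\lambda)={}&\cN(v_1+z)+\sum_i\dot\gamma_iK_\eps(\cdot-x_i^+)+\PP\big(\psi\nabla\curl(v_1+z)\big)\\
&+\sum_\alpha K*\big(\zeta_{\dot Q_\alpha}(y/\eps)\big)+\sum_\alpha\PP\big(\omega_\alpha(u_\lambda-\dot x_\alpha)^\perp\big).
\end{align*}
In $H$ the third term is $O(M^Ch^{1/2})$ and the fourth is $O(h^{-C}\eps)$. On the support of $\omega_\alpha$,
\[
u_\lambda-\dot x_\alpha=\nabla^\perp\big(\Gamma_\alpha\psi_0(y/\eps)+\eps^2\Psi_{Q_\alpha}(y/\eps)+b_\alpha|y|^2\big)+O(h^{-C}\eps^2).
\]
We insert this in the fifth term. The products of two radial factors are gradients. By \eqref{eq:core}, so is the sum of the two products that pair $\varphi$ with $\Psi_{Q_\alpha}$ and $\zeta_{Q_\alpha}$ with $\psi_0$. What remains is bounded by $h^{-C}$ on a disc of radius $\eps$. So the fifth term is $O(h^{-C}\eps)$ as well.

By \eqref{eq:z}, \eqref{eq:zsmall} and \eqref{eq:Si} we arrive at
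\[
\cN(u_\lambda)=\cN(v_1)+\PP\divv R_1+\sum_i\dot\gamma_i(K_\eps-K_\rho)(\cdot-x_i^+)+o(1).
\]
By Newton's theorem $K_\eps-K_\rho$ is supported in $B_\rho$, and its squared norm is at most $C|\log\eps|$. Each point lies in at most $1+CM\rho/r$ of the discs $B_\rho(x_i^+)$. By \eqref{eq:gammadot} the squared norm of the sum is at most
\[
\Big(1+\frac{CM\rho}{r}\Big)\,M\,\frac{C|\log\eps|}{M^2r^4}\to0.
\]
Hence $\cN(u_\lambda)\to F$.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
By a diagonal argument it suffices to obtain the four limits up to an arbitrarily small error.

\textbf{Step 1.} We insert a curve whose length is proportional to $\sqrt{D/e}$. Take a radial $g\in\cC_c^\infty(B_1)$ with $g=|x|^2$ on $B_{1/2}$. Let $T_a$ be the area preserving map that rotates $x$ by the angle $ag(x)$. Let $\Sigma_*\subset B_{1/2}$ be a circle not centred at $0$. The length of $T_a\Sigma_*$ is
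\[
\ell(a)=\int_{\Sigma_*}|\bt+2a(x\cdot\bt)x^\perp|\,ds.
\]
This is smooth and convex in $a$ and tends to infinity. So for a large constant $c$ there is a smooth $a(t)$ with $\ell(a(t))=c\sqrt{D/e}$.

Let $y(t)$ be a trajectory of $v$ and let $\eta>0$ be small. Near $y(t)$ write $v-\dot y=\nabla^\perp\psi$ with $\psi(y(t),t)=0$. Take $\chi_0\in\cC_c^\infty(B_2)$ equal to $1$ on $B_1$, and put
\[
v'=v-\nabla^\perp\Big(\chi_0\Big(\frac{x-y}{\eta}\Big)\psi\Big)+\dot a\,g\Big(\frac{x-y}{\eta}\Big)(x-y)^\perp.
\]
The difference $v'-v$ has the form $\eta B_\eta((x-y)/\eta,t)$, with $B_\eta$ supported in $B_2$ and bounded in $\cC^1$. Hence $v'\to v$ and $\cN(v')\to\cN(v)$ in $H$ as $\eta\to0$.

The curve $\Sigma_t=y(t)+\eta T_{a(t)}\Sigma_*$ is transported by $v'$. Its length $L$ satisfies $2k^2L^2=D/e$ for a constant $k>0$. With $\tau=2e/L$, \eqref{eq:sub1} gives
\begin{equation}\label{eq:work}
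\dot D=-2k^2L^2D,\qquad\tau\dot L=-\dot e-D.
\end{equation}
Choose the datum of $\Psi$ in Lemma \ref{lem:jet} with Fourier transform concentrated near $\pm k$ and with $D_\Psi(0)=D(0)$. By the first identity in \eqref{eq:work}, $D_\Psi$ and $e_\Psi$ are then as close to $D$ and $e$ as we wish.

\textbf{Step 2.} We move the stress away from the curve and balance the force of the jet. Points have zero capacity. So there are cutoffs $0\leq\chi_\eta\leq1$, moving with $y(t)$ and vanishing on $B_{2\eta}(y(t))$, with $\chi_\eta\to1$ in $H^1$. Then $\divv(\chi_\eta^2R)\to\divv R$ in $L^2$.

For $\eta'\ll\eta$ let $\varrho$ be the square of a smooth function supported in $(\eta',2\eta')$, with $\int\varrho=1$. Put
\[
R'=\chi_\eta^2\big(R+s(t)\id\big)+\tau\varrho(n)\big(\bn\otimes\bn+\eta\id\big).
\]
Below, $o(1)$ refers to $\eta'\to0$ followed by $\eta\to0$. Since $\bn\otimes\bn=\id-\bt\otimes\bt$, \eqref{eq:curvature} and \eqref{eq:work} give, independently of $s$,
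\begin{gather}
\cN(v')+\PP\divv R'=f-\tau\cF(\Sigma_t)+o(1),\label{eq:companion}\\
-\int_0^t\!\!\int R':\nabla v'=G(t)-e(t)+e(0)-\int_0^tD+o(1).\nonumber
\end{gather}
Define $s(t)$ by
\[
\frac12\int\tr R'\,dx=\sigma-e(0)-\int_0^t\!\!\int R':\nabla v'.
\]
The left-hand side is $\frac12\int\tr R+e+s\int\chi_\eta^2+o(1)$. So $s>0$ by \eqref{eq:sub2}.

\textbf{Step 3.} The two terms of $R'$ have disjoint supports, and \eqref{eq:balance} holds by construction. So Proposition \ref{prop:stress} applies to $(v',R')$, with $\Omega_t$ the exterior of the curve $\{n=\eta'/2\}$. We obtain fields $u_\lambda\rightharpoonup v'$ with $\frac12\|u_\lambda(0)-v'(0)\|^2\to\sigma-e(0)$, for which $\cN(u_\lambda)$ tends to the expression in \eqref{eq:companion}.

Near $\Sigma_t$ we have $u_\lambda\to v'$ with five space derivatives. So the image of $\Sigma_0$ under the flow of $u_\lambda$ converges to $\Sigma_t$ in $\cC^4$. Fix a large $\lambda$ and apply Lemma \ref{lem:jet} to $u_\lambda$ and this curve. Up to arbitrarily small errors, the jet adds the force $\tau\cF(\Sigma_t)$, the initial energy $e(0)$ and the dissipation rate $D$. With $f^\nu=\cN(u^\nu)-\nu\Delta u^\nu$ the proposition follows.
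\end{proof}

We now pass to rough subsolutions, for which no energy has to be added to the datum.

\begin{lemma}\label{lem:rough}
Let $v\in\cC^0([0,T];H_w)$, and let $R\in L^\infty(0,T;L^1)$ be positive semidefinite, with $\cN(v)+\PP\divv R=0$ in distributions. Suppose that
\[
\frac12\int(|v|^2+\tr R)\,dx\leq\frac12\|v(0)\|^2-b(t)\quad\text{for a.e. }t,
\]
where $b\geq0$ is non-decreasing and $\int_0^Tdt/b<\infty$. Then for any $\nu_n\to0$, $v$ is the limit of a dissipative inviscid sequence of smooth solutions with $f_n\to0$ in $\cC^0([0,T];H)$.
\end{lemma}
\begin{proof}
Mollify $v$ and $v\otimes v+R$ at scale $\ell$, averaging over the times in $(t,t+\ell)$, and call the results $\bar v$ and $\bar V$. With $\vartheta=1-\ell/T$ put
\[
v_\ell(t)=\vartheta\bar v(\vartheta t),\qquad R_\ell(t)=\vartheta^2\bar V(\vartheta t)-v_\ell\otimes v_\ell+\ell\id.
\]
Then $R_\ell>0$ by Jensen's inequality, $\cN(v_\ell)+\PP\divv R_\ell=0$ on $[0,T]$, and $v_\ell\rightharpoonup v$. Since $\|v_\ell\|\leq\|v(0)\|$, also $v_\ell(0)\to v(0)$ in $H$. For $\ell\leq T/2$ and $\tilde b(t)=b(t/2)$,
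\[
\frac12\int(|v_\ell|^2+\tr R_\ell)\,dx\leq\frac12\|v(0)\|^2-\tilde b(t)+\ell.
\]

Let $J=\int_0^Tdt/\tilde b$. Monotonicity gives $t\leq J\tilde b(t)$, and it allows us to choose a smooth $e$ with $0<e\leq\tilde b/4+\ell$ and $\int_0^Tdt/e\leq5J$. Define
\[
\frac1{D(t)}=2J+\int_0^t\frac{ds}{e},\qquad\sigma_\ell=\frac12\big(\|v(0)\|^2-\|v_\ell(0)\|^2\big)+4\ell.
\]
Then $D\geq1/(7J)$ and $\int_0^tD\leq\tilde b(t)/2$. So $(v_\ell,R_\ell,0,\sigma_\ell,e,D)$ is a dissipative subsolution. As $\sigma_\ell\to0$, Proposition \ref{prop:realize} with $\ell=\ell_n\to0$ slowly gives the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap} (ii)]
The condition is necessary by part (i), because $G$ is non-decreasing. It is sufficient by Lemma \ref{lem:rough} with $R=0$ and $b=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
With $m_j=m(2^{-j})$ take the shear flow
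\[
v_0=\sum_{j\geq1}m_j\sin(2\pi2^jx_2)\,e_1.
\]
The sequence $m_j$ decreases geometrically and $2^jm_j$ increases geometrically, so $v_0\in\cC^m$. Let $\tau_j=16\cdot2^{-j}/m_j$ and $t_j=\sum_{i>j}\tau_i$. We define $v$ by reducing the $j$-th coefficient linearly to zero during $[t_j,t_{j-1}]$. On this interval $\cN(v)+\PP\divv R=0$ with
\[
R_{12}=-\frac{m_j^2}{32\pi}\cos(2\pi2^jx_2),\qquad R_{11}=R_{22}=\frac{m_j^2}{32\pi}.
\]
For $t\geq t_0$ we have $v=0$ and take $R=0$.

On $[t_j,t_{j-1}]$ the mode $j+1$ has already been removed, so $G\geq m_{j+1}^2/4\geq m_j^2/16$. Hence the inequality of Lemma \ref{lem:rough} holds with $b=m_j^2/32$ on this interval and $b=m_1^2/32$ for $t\geq t_0$. Finally
\[
\int_0^{t_0}\frac{dt}{b}=512\sum_j2^{-j}m_j^{-3}<\infty.\qedhere
\]
\end{proof}

\section{The density result}\label{sec:dense}

We prove Theorem \ref{thm:dense} by iterating Proposition \ref{prop:realize}. The proof has two steps.

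\textbf{Step 1.} We show that the datum and the force produced by Proposition \ref{prop:realize} belong to a new dissipative subsolution. It dissipates almost as much as the old one, but needs far less additional energy.

\begin{lemma}\label{lem:iterate}
Let $(v,R,f,\sigma,e,D)$ and $u^\nu,f^\nu$ be as in Proposition \ref{prop:realize}, and let $\sigma'>0$. For all small $\nu$ there is a dissipative subsolution $(v',R',f^\nu,\sigma',e',D')$ with $v'(0)=u^\nu(0)$ and $\int_0^T|D'-D|\,dt<\sigma'/4$.
\end{lemma}
\begin{proof}
Let $\vartheta:[0,T]\to[0,1]$ be smooth, with $\vartheta(0)=1$ and $\vartheta=0$ for $t\geq t_*$. Put
\[
e'=(1-\vartheta)e+\vartheta\frac{\sigma'}4,\qquad\frac1{D'(t)}=\frac1{D(0)}+\int_0^t\frac{ds}{e'}.
\]
Then $D'\to D$ uniformly as $t_*\to0$. Fix $t_*$ so that $\int_0^T|D'-D|<\sigma'/4$.

Let $w=u^\nu-v$, $v'=v+\vartheta w$ and $R''=(1-\vartheta)R+\vartheta(1-\vartheta)w\otimes w$. Then
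\begin{equation}\label{eq:convex}
v'\otimes v'+R''=\vartheta\,u^\nu\otimes u^\nu+(1-\vartheta)(v\otimes v+R),
\end{equation}
and therefore
\[
F:=f^\nu-\cN(v')-\PP\divv R''=(1-\vartheta)(f^\nu-f)-\vartheta\nu\Delta u^\nu-\dot\vartheta w.
\]
As $\nu\to0$, $F\to0$ in $\cC^0([0,T];H^{-1})$. So $S=\nabla\Delta^{-1}F+(\nabla\Delta^{-1}F)^T$ satisfies $\divv S=F$ and tends to zero in $\cC^0([0,T];L^2)$. The stress $R'=R''+S+(\nu+|S|^2)^{1/2}\id$ is positive definite, and \eqref{eq:sub1} holds.

Condition \eqref{eq:sub2} for the old subsolution reads $E+2e+\int_0^tD<E_0$, where
\[
E(t)=\frac12\int(|v|^2+\tr R)\,dx-\int_0^t\langle f,v\rangle,\qquad E_0=\frac12\|v(0)\|^2+\sigma.
\]
We have $\frac12\|v'(0)\|^2\to E_0$, and by \eqref{eq:energy}
\[
\frac12\|u^\nu(t)\|^2-\int_0^t\langle f,v\rangle\to E_0-\int_0^tD.
\]
Let $E'$ be the analogue of $E$ for the new tuple. Taking the trace in \eqref{eq:convex} gives $E'\leq E_0-\int_0^tD-2(1-\vartheta)e+o(1)$. Hence
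\[
E'+2e'+\int_0^tD'\leq\frac12\|v'(0)\|^2+\frac34\sigma'+o(1),
\]
which gives \eqref{eq:sub2} for small $\nu$.
\end{proof}

\textbf{Step 2.} We iterate, retaining the dissipation at all viscosities used before.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Choose a smooth pair $(u_0^0,f^0)$ whose components are within $\eta/20$ of $\bar v_0$ and within $\eta'/2$ of $\bar f$. Let $v$ be the smooth Euler solution with this datum and force. Put $\sigma_1=\eta^2/4$ and
\[
R=\frac{\sigma_1}{8}\id,\qquad e=\frac{\sigma_1}{8},\qquad D=\frac{\sigma_1}{8(T+t)}.
\]
Then $(v,R,f^0,\sigma_1,e,D)$ is a dissipative subsolution with $\int_0^TD=\eta^2(\log2)/32>\eta^2/50$. Choose $\sigma_k>0$, $k\geq2$, with
\[
\sum_{k\geq2}\sqrt{3\sigma_k}<\frac{\eta}{20},\qquad\sum_{k\geq2}\sigma_k<\int_0^TD-\frac{\eta^2}{50}.
\]

Let $\mathcal X$ be the set of pairs $(u_0,f)\in H\times\cC^0([0,T];H)$ with $\|u_0-\bar v_0\|\leq\eta$, equipped with the metric of $H^{-1}\times\cC^0([0,T];H)$. Let $\mathcal U_\nu\subset\mathcal X$ consist of the pairs whose Leray solution at viscosity $\nu$ satisfies $\nu\int_0^T\|\nabla u\|^2>\eta^2/50$. This set is open. Indeed, by the Aubin--Lions lemma and uniqueness, convergence in $\mathcal X$ implies weak convergence of the solutions in $L^2(0,T;H^1)$, and the norm is weakly lower semicontinuous.

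Suppose we have a dissipative subsolution with datum $u_0^{k-1}$, force $f^{k-1}$, $\sigma=\sigma_k$ and $\int_0^TD>\eta^2/50+\sum_{j>k}\sigma_j$. Apply Proposition \ref{prop:realize} with a small $\nu_k<1/k$, and put $(u_0^k,f^k)=(u^{\nu_k}(0),f^{\nu_k})$. Then
\[
\|u_0^k-u_0^{k-1}\|\leq\sqrt{3\sigma_k},\qquad(u_0^k,f^k)\in\mathcal U_{\nu_k},
\]
and the distance in $\mathcal X$ from the previous pair is as small as we wish. Choose $r_k>0$ such that $\mathcal U_{\nu_k}$ contains the closed ball of radius $r_k$ around $(u_0^k,f^k)$. We require the distance at step $k$ to be less than $2^{-k-1}\min\{\eta',r_1,\dots,r_{k-1}\}$. Lemma \ref{lem:iterate} with $\sigma'=\sigma_{k+1}$ provides the subsolution for the next step.

The pairs converge strongly in $H\times\cC^0([0,T];H)$. Their limit $(v_0,f)$ satisfies $\|v_0-\bar v_0\|<\eta$ and $\sup_t\|f-\bar f\|<\eta'$, and it lies in $\mathcal U_{\nu_k}$ for every $k$.
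\end{proof}

\end{document}
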